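# The Tits alternative for Helly, injective and systolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ act geometrically on an injective metric space or on a systolic complex of any dimension. We prove that every subgroup of $G$ is either finitely generated and virtually abelian, or contains an undistorted free group of rank two. This establishes the Tits alternative for Helly groups, Garside groups, systolic groups, and finitely presented C(6) and C(4)–T(4) small cancellation groups. We also show that a non-amenable group acting properly on a weakly modular graph of bounded degree contains a free group of rank two.

## 1. Introduction

A metric space is *injective* if every family of closed balls $B(x_i,r_i)$ with $d(x_i,x_j)\le r_i+r_j$ has a common point. A connected graph is *Helly* if pairwise intersecting balls have a common vertex. A simplicial complex is *systolic* if it is flag and simply connected, and its vertex links have no induced cycles of length 4 or 5.

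An isometric action is *proper* if $\{g: d(o,go)\le R\}$ is finite for every $R$. It is *geometric* if it is also cobounded. Helly and systolic groups are the groups acting properly and cocompactly by automorphisms on Helly graphs and systolic complexes.

### Previous results

Nonpositively curved groups are expected to satisfy the Tits alternative. The closest known cases are the following.

- It holds for cubulated groups [SW, CS], and there is a version for finite rank median spaces [F]. It also holds for hierarchically hyperbolic groups [DHS].
- Osajda and Przytycki proved it for groups acting geometrically on **two-dimensional** systolic complexes and on B(6) complexes [OP2], and on two-dimensional CAT(0) complexes [OP3].
- Duda deduced it for C(3)–T(6) groups. For C(6) and C(4)–T(4) groups he proved the weaker statement that torsion subgroups are finite [D]. Torsion subgroups in the Helly and graphical small cancellation settings are studied in [HaO] and [LG].
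- Druţu, Spriano and Zbinden showed that Helly and systolic groups that are not virtually cyclic either have linear divergence or are acylindrically hyperbolic [DSZ]. This concerns the whole group, and gives free subgroups only in the second case.

To my knowledge, the Tits alternative was open for each of the classes in Corollary B below.

### New results

**Theorem A.** *Let $G$ be a systolic group, or a group acting geometrically on an injective metric space. Then every subgroup of $G$ is either finitely generated and virtually abelian, or contains a free group of rank two that is undistorted in $G$.*

**Corollary B.** *The conclusion of Theorem A holds for:*

1. *Helly groups;*
2. *Garside groups, and weak Garside groups of finite type;*
3. *systolic groups of every dimension;*
4. *finitely presented C(6) and C(4)–T(4) small cancellation groups.*

Indeed, Helly groups act geometrically on injective spaces and include the finitely presented C(4)–T(4) groups [CCGHO] and the groups in (2) [HuO]. Finitely presented C(6) groups are systolic by a theorem of Wise; see [OPr].

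Theorem A is deduced from two more general theorems. Throughout, a *space* is a geodesic metric space or the vertex set of a connected graph. Put
$$\Delta(z,x,y)=d(z,x)+d(x,y)-d(z,y),\qquad I(z,y)=\{x:\Delta(z,x,y)=0\}.$$
Call a space *merging* if there is $K\ge1$ with the following property.

> **(M)** For all $z,x,y$ there is $u\in I(x,y)\cap I(z,y)$ with $d(x,u)\le K\,\Delta(z,x,y)$.

A space has *bounded geometry* if there are $r_0\ge 1$ and a function $\beta$ such that every ball of radius $R$ is covered by $\beta(R)$ balls of radius $r_0$. This holds for graphs of bounded degree. It also holds for spaces with a geometric action, where we choose $r_0$ so that orbits are $r_0$-dense. We fix a basepoint $o$ and write $|g|=d(o,go)$.

**Theorem C.** *Let $\Gamma$ act isometrically on a merging space of bounded geometry. Suppose that some symmetric finitely supported random walk on $\Gamma$ has positive drift in the space. Then $\Gamma$ contains a free group of rank two whose orbit map is a quasi-isometric embedding.*

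*The drift hypothesis holds whenever $\Gamma$ is non-amenable and acts properly. Injective spaces and weakly modular graphs are merging.*

**Theorem D.** *Let a semihyperbolic group $G$ act geometrically on a space $X$ with the following two properties.*

> **(C)** There are $C\ge0$ and $\sigma\colon X\times X\times[0,1]\to X$ such that $\sigma(x,x,\lambda)=x$ and, for all $g\in G$,
> $$d\big(g\sigma(x,y,\lambda),\sigma(x',y',\lambda)\big)\le(1-\lambda)d(gx,x')+\lambda\, d(gy,y')+C.$$
>
> **(H)** There is $\nu\ge2$ such that a finite family of balls has a common point whenever any $\nu$ or fewer of them do.

*Then every finitely generated amenable subgroup of $G$ is virtually abelian.*

The Euclidean plane is not merging, so these results do not settle the Tits alternative for general CAT(0) groups.

### Method and credit

The strategy for Theorem C resembles Lamy and Przytycki's proof of the Tits alternative for the tame automorphism group [LP]. There, failure of the contraction needed for ping-pong produces arbitrarily large *almost flat* quadrilaterals. These are turned into *exactly flat* objects, which are then controlled by discrete local data.

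Our argument has a similar outline, with the metric defect $\Delta$ in place of the angle defect. Failure of ping-pong produces almost degenerate triangles at many scales. Property (M) makes them exactly degenerate at one common point, where only boundedly many local configurations exist. This needs no disc diagrams, so it works in every dimension.

The local count is a form of Cannon's cone type argument; compare [La]. The drift of random walks was recently used by Hou, Izeki, Ji, Karlsson and Wu to show that torsion subgroups of CAT(0) groups are finite [HIJKW]. The proof of Theorem D averages horofunctions, as in Adams–Ballmann [AdB], and uses the normal structure argument of Brodskii and Milman.

## 2. Straightening almost degenerate triangles

The function $\Delta$ is nonnegative and 2-Lipschitz in each variable. Expanding both sides gives
$$\Delta(z,x,w)+\Delta(x,y,w)=\Delta(z,x,y)+\Delta(z,y,w).\tag{1}$$
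Thus, if $y\in I(x,w)$, then $\Delta(z,x,y)\le\Delta(z,x,w)$, with equality if also $y\in I(z,w)$. We also use that $u\in I(x,y)$ implies $I(x,u)\cup I(u,y)\subseteq I(x,y)$.

**Lemma 1.** *Injective spaces and weakly modular graphs satisfy (M) with $K=1$.*

*Proof.* In an injective space, take the three balls centred at $x,y,z$ whose radii have pairwise sums equal to the corresponding distances. A common point $u$ lies in all three intervals, and $d(x,u)=\Delta(z,x,y)/2$.

In a weakly modular graph, every triple $x,y,z$ has an equilateral quasi-median [CCHO, Ch. 2]. This means that there are vertices $x',y',z'$ at pairwise distance $k\ge0$ with $d(x,y)=d(x,x')+k+d(y',y)$, and likewise for the other two pairs. Then $y'\in I(x,y)\cap I(z,y)$ and
$$d(x,y')=d(x,x')+k\le 2d(x,x')+k=\Delta(z,x,y).\qquad\square$$

**Lemma 2.** *Let $X$ be a merging space of bounded geometry. There are $N\in\mathbb N$, $\eta\in(0,1)$ and $\theta_0>0$ such that, for $\theta\ge\theta_0$, there are no points $b,y_1,\dots,y_N,z_1,\dots,z_N$ satisfying all of:*

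1. *$\Delta(b,y_i,y_{i+1})\le\eta\theta$ for $i<N$;*
2. *$\Delta(z_i,b,y_i)\le\eta\theta$ for all $i$;*
3. *$\Delta(z_i,b,y_j)\ge\theta$ for $i<j$.*

*Proof.* Set $r=2r_0+1$ and $R=K(r+2)$. Choose
$$N>(2R+2r_0+2)^{\beta(R)},\qquad \eta=\tfrac18(14K^2)^{-N},\qquad\theta_0=2r.$$
Suppose that such points exist.

*Step 1: making the triangles exactly degenerate.* Put $\rho_i=(14K^2)^{N+1-i}\eta\theta$. By downward induction we find $b_i,y_i'$ with
$$d(b,b_i)\le\rho_i,\qquad d(y_i,y_i')\le\rho_i,\qquad b_i\in I(z_i,y_i'),$$
and with $I(b_i,y_i')\subseteq I(b_{i+1},y_{i+1}')$ for $i<N$.

Take $y_N'=y_N$, and obtain $b_N$ by applying (M) to $(z_N,b,y_N)$. For the inductive step write $\rho=\rho_{i+1}$. We have $\Delta(b_{i+1},y_i,y_{i+1}')\le5\rho$. So (M) gives $y_i'\in I(b_{i+1},y_{i+1}')$ with $d(y_i,y_i')\le5K\rho$. Next,
$$\Delta(z_i,b_{i+1},y_i')\le\eta\theta+2\rho+10K\rho\le13K\rho.$$
So (M) gives $b_i\in I(b_{i+1},y_i')\cap I(z_i,y_i')$ with $d(b_{i+1},b_i)\le13K^2\rho$. These points have the required properties.

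Let $c=b_1$. For every $j$ we have $c\in I(b_j,y_j')\subseteq I(z_j,y_j')$. Since $\rho_1=\theta/8$, we obtain
$$\Delta(z_j,c,y_j')=0,\qquad \Delta(z_i,c,y_j')\ge\theta/2\ge r\quad(i<j).$$

*Step 2: counting local configurations.* Let $f_i=d(z_i,\cdot)-d(z_i,c)$, and fix $i<j$. On a geodesic from $c$ to $y_j'$ there is a point $w$ with $r\le\Delta(z_i,c,w)\le r+2$. By (M) there is $u\in I(c,w)\cap I(z_i,w)$ with $d(c,u)\le R$. By (1),
$$\Delta(z_i,c,u)=\Delta(z_i,c,w)\ge r,\qquad\Delta(z_j,c,u)\le\Delta(z_j,c,y_j')=0.$$
Hence $f_j(u)-f_i(u)\ge r$.

Cover $B(c,R)$ by at most $\beta(R)$ balls of radius $r_0$ with centres $p_k\in B(c,R+r_0)$. The $f_i$ are 1-Lipschitz, so any two of them differ by at least $r-2r_0=1$ at some $p_k$. The $N$ integer vectors $(\lfloor f_i(p_k)\rfloor)_k$ are therefore distinct. Since $|f_i(p_k)|\le R+r_0$, this contradicts the choice of $N$. $\square$

## 3. Free subgroups

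Fix $X,N,\eta,\theta_0$ as in Lemma 2. The *excess* of a finite sequence of points is
$$e(q_0,\dots,q_L)=\sum_{k<L}d(q_k,q_{k+1})-d(q_0,q_L).$$
By the triangle inequality, it does not increase on passing to a subsequence. Call the sequence *$\theta$-good* if:

- **(a)** its excess is at most $\eta\theta$, and $d(q_k,q_{k+1})\ge\theta$ for all $k$;
- **(b)** for all $z\in X$ and $0\le j<k\le L$,
$$\Delta(z,q_j,q_{j+1})\le\eta\theta\quad\Longrightarrow\quad\Delta(z,q_j,q_k)\le2\theta.$$

Fix an integer $T>3/\eta$. The next lemma replaces the usual ping-pong lemma.

**Lemma 3.** *Let $J\ge2$, and suppose that $(q_{iT},q_{iT+1},\dots,q_{(i+2)T})$ is $\theta$-good for $0\le i\le J-2$. Then $d(q_0,q_{JT})\ge J(T-3)\theta$.*

*Proof.* Put $z=q_0$ and $\varepsilon_k=\Delta(z,q_k,q_{k+1})\ge0$. For $j<k$, telescoping gives
$$\varepsilon_j+\dots+\varepsilon_{k-1}=e(q_j,\dots,q_k)+\Delta(z,q_j,q_k).\tag{2}$$
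Call $\{iT,\dots,(i+1)T-1\}$ block $i$. Suppose that $i\le J-2$ and that block $i$ contains an index $j$ with $\varepsilon_j\le\eta\theta$. By goodness and (2), the sum of the $\varepsilon_k$ from $j$ to the end of block $i+1$ is at most $3\theta$. In particular, block $i+1$ contains an index $k$ with $\varepsilon_k\le3\theta/T\le\eta\theta$.

Since $\varepsilon_0=0$, induction shows that the sum over every block is at most $3\theta$. Therefore
$$d(q_0,q_{JT})=\sum_{k<JT}\big(d(q_k,q_{k+1})-\varepsilon_k\big)\ge JT\theta-3J\theta.\qquad\square$$

Let $W_n$ be the product of $n$ independent isometries of $X$ with a symmetric finitely supported law $\mu$. By the subadditive ergodic theorem, $|W_n|/n$ converges almost surely to a constant $\ell$, the *drift*.

**Lemma 4.** *Suppose $\ell>0$. For every $L\ge2$ and $\delta>0$ there are $m\in\mathbb N$ and $\theta>0$ such that $(W_{km}o)_{k=0}^L$ is $\theta$-good with probability at least $1-\delta$.*

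*Proof.* Choose an integer $M$ with $LN/M\le\delta/2$. For $n\in\mathbb N$, put $\theta=\ell n/2$ and $p_k=W_{kn}o$. Let $A$ be the event that $p_0,\dots,p_{L^M}$ have excess at most $\eta\theta$ and pairwise distances at least $\theta$.

For fixed $j<k$, we have $d(p_j,p_k)/n\to\ell(k-j)$ in probability as $n\to\infty$. Hence we can fix $n$ with $\theta\ge\theta_0$ and $\mathbb P(A^c)\le\min(\delta/2,1/M)$.

For $0\le i<M$, let $B_i$ be the event that there are $z\in X$ and $0\le k\le L^{i+1}$ with
$$\Delta(z,p_0,p_{L^i})\le\eta\theta,\qquad\Delta(z,p_0,p_k)>2\theta.$$
These events depend on finitely many steps, so they are measurable.

We claim that on $A$, fewer than $N$ of the $B_i$ occur. Otherwise take $i_1<\dots<i_N$ with witnesses $z_a,k_a$, and put $b=p_0$ and $y_a=p_{L^{i_a}}$. The first two conditions of Lemma 2 hold. For $a<a'$ we have $k_a\le L^{i_{a'}}$, so (1) gives
$$\Delta(z_a,b,y_{a'})\ge\Delta(z_a,b,p_{k_a})-\Delta(b,p_{k_a},y_{a'})\ge2\theta-\eta\theta\ge\theta.$$
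This contradicts Lemma 2 and proves the claim.

Consequently $\sum_i\mathbb P(B_i)\le N-1+M\,\mathbb P(A^c)\le N$. Choose $i$ with $\mathbb P(B_i)\le N/M$, and put $m=nL^i$. Condition (a) holds on $A$. By stationarity of the increments, for each $j<L$ the probability that (b) fails at that $j$ is at most $\mathbb P(B_i)$. The total probability of failure is at most $\delta/2+LN/M\le\delta$. $\square$

*Proof of Theorem C.* Apply Lemma 4 with $L=2T$ and $\delta=1/100$. Choose independent elements $g_{a,k}$ of law $\mu^{*m}$, for $1\le a\le4$ and $1\le k\le T$. Put
$$g_a=g_{a,1}\cdots g_{a,T},\qquad g_a^{-1}=g_{a,T}^{-1}\cdots g_{a,1}^{-1}.$$

Consider the 48 words $g_a^{\pm1}g_b^{\pm1}$ with $a\ne b$. Since $\mu$ is symmetric, each expands into $2T$ independent factors of law $\mu^{*m}$. Applying its partial products to $o$ gives a sequence that is $\theta$-good with probability at least $99/100$. Fix an outcome for which all 48 sequences are good.

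Set $u=g_1g_2$ and $v=g_3g_4$. A reduced word $w$ of length $k\ge1$ in $u^{\pm1},v^{\pm1}$ is a word of length $2k$ in the $g_a^{\pm1}$, in which consecutive letters have different indices. Goodness is invariant under isometries, so Lemma 3 gives
$$|w|\ge2k(T-3)\theta.$$
Thus $u,v$ freely generate a free group whose orbit map is a quasi-isometric embedding.

Now let $\Gamma$ be non-amenable and act properly. Let $\mu$ be uniform on a finite symmetric set generating a non-amenable subgroup. By Kesten's theorem there is $\rho<1$ with $\mathbb P(W_n=\gamma)\le\rho^n$ for all $\gamma$.

By induction on the integer $R$, the ball $B(o,R)$ is covered by $\beta(r_0+1)^R$ balls of radius $r_0$. By properness, $\#\{\gamma:|\gamma|\le R\}$ then grows at most exponentially. So $\mathbb P(|W_n|\le\varepsilon n)\to0$ for small $\varepsilon>0$, and $\ell>0$. The last assertion of the theorem is Lemma 1. $\square$

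## 4. Amenable subgroups

In this section $G$ and $X$ satisfy the hypotheses of Theorem D. We use these standard facts about semihyperbolic groups ([AlB]; [BH, III.Γ.4]):

- centralisers of finite sets are finitely generated;
- finitely generated abelian subgroups are undistorted;
- polycyclic subgroups are virtually abelian.

Below, $t$ is a large parameter, and $O(1)$ denotes a bound independent of $t$.

### 4.1 Convexity

Call $f\colon X\to\mathbb R$ *convex* if
$$f(\sigma(x,y,\lambda))\le(1-\lambda)f(x)+\lambda f(y)+C$$
for all $x,y,\lambda$. By (C), distance functions are convex. Convexity is preserved by adding constants, by pointwise limits and by suprema.

Given $x_1,\dots,x_\nu$, put $\bar x_1=x_1$ and $\bar x_k=\sigma(\bar x_{k-1},x_k,1/k)$. The *average* $\bar x_\nu$ satisfies $f(\bar x_\nu)\le\frac1\nu\sum_i f(x_i)+\nu C$ for every convex $f$.

Let $\mathcal H$ be the pointwise closure of the set of functions $h_p=d(p,\cdot)-d(p,o)$, $p\in X$. It is compact, and its elements are convex, 1-Lipschitz and vanish at $o$. The group $G$ acts on it by $(gh)(x)=h(g^{-1}x)-h(g^{-1}o)$, so that $gh_p=h_{gp}$. A function is *elementary* if it is an element of $\mathcal H$ plus a constant.

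**Lemma 5.** *Let $\mathcal F$ be a family of elementary functions containing $d(o,\cdot)-R$ for some $R$. If any $\nu$ or fewer members are simultaneously at most $a$ at some point, then all members are simultaneously at most $a+r_0+1$ at some point.*

*Proof.* We may assume $a=0$. Choose a finite set $Q$ whose $r_0$-neighbourhood contains $B(o,R+1)$.

Take a finite subfamily containing $d(o,\cdot)-R$, and choose a witnessing point for each of its $\nu$-tuples. Approximate each member $f$ by a function $f'=d(p,\cdot)+\text{const}$, within $1/2$ on $Q$ and on these witnesses. Leave $d(o,\cdot)-R$ unchanged. By (H), the balls $\{f'\le1/2\}$ have a common point, which lies in $B(o,R+1)$. A point $q\in Q$ within $r_0$ of it satisfies $f(q)\le r_0+1$ for every $f$ in the subfamily. Since $Q$ is finite, one $q$ works for all finite subfamilies. $\square$

For a finite symmetric set $S\subset G$, put $\delta_S(x)=\max_{s\in S}d(x,sx)$. This function is convex by (C).

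**Lemma 6.** *For all large $t$, let $f_t\colon X\to\mathbb R$ be a supremum of elementary functions. Suppose that:*

1. *$f_t\ge d(o,\cdot)-2t$;*
2. *$f_t(x_t)\le-at$ for some points $x_t$ and a constant $a>0$;*
3. *$|f_t(sx)-f_t(x)|\le\kappa$ for all $x\in X$ and $s\in S$, with $\kappa$ independent of $t$.*

*Then for every $\varepsilon>0$ and all large $t$ there is $x$ with $f_t(x)\le0$ and $\delta_S(x)\le\varepsilon t$.*

*Proof.* Put $E_t=\{f_t\le0\}$, and suppose $\operatorname{diam}E_t\le Dt$. Initially we may take $D=4$.

If $y\in sE_t$ with $s\in S$, then $f_t(y)\le\kappa$. The point $\sigma\big(y,x_t,(\kappa+C)/(at)\big)$ then lies in $E_t$ and is at distance $O(1)$ from $y$. This has two consequences. First, $\delta_S\le Dt+O(1)$ on $E_t$. Second, the function $\rho_t(x)=\sup_{y\in E_t}d(x,y)$ satisfies condition 3, with a different constant.

Consider the family consisting of $d(o,\cdot)-2t$, the elementary functions defining $f_t$, and the functions
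$$d(y,\cdot)-(1-1/\nu)Dt,\qquad y\in E_t.$$
Any $\nu$ members are at most $\nu C$ at the average of $\nu$ points of $E_t$ chosen to include all the centres $y$ involved. Lemma 5 gives $w_t$ with $f_t(w_t)\le O(1)$ and $\rho_t(w_t)\le(1-1/\nu)Dt+O(1)$. The point $x_t'=\sigma(w_t,x_t,1/2)$ therefore satisfies
$$f_t(x_t')\le-at/2+O(1),\qquad\rho_t(x_t')\le\big(1-\tfrac1{2\nu}\big)Dt+O(1).$$

Put $D'=(1-\frac1{4\nu})D$ and $f_t'=\max(f_t,\rho_t-D't)$. For large $t$, the functions $f_t'$ satisfy conditions 1–3 with the points $x_t'$ and new constants. The set $\{f_t'\le0\}$ lies in $E_t$ and has diameter at most $D't$. After finitely many repetitions we have $D<\varepsilon$, and the bound $\delta_S\le Dt+O(1)$ finishes the proof. $\square$

### 4.2 Horofunctions of an amenable subgroup

Let $\Gamma\le G$ be finitely generated and amenable. Let $Z$ be its centraliser in $G$, let $A$ be the centre of $Z$, and put $\Lambda=\Gamma A$.

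The group $Z$ is finitely generated. Choose a finite symmetric set $S\subset\Gamma\cup Z$ that contains $1$ and generates $\Gamma Z$. Then $A$ is the centraliser of $S$, so it is finitely generated. Thus $\Lambda$ is finitely generated and amenable, and it commutes with $Z$. We will prove that $\Lambda$ has polynomial growth.

**Lemma 7.** *There is $C_1$ with $d(x,Ao)\le C_1(\delta_S(x)+1)$ for all $x\in X$.*

*Proof.* If $\delta_S(y)\le R$ and $d(y,go)\le r_0$, then $|g^{-1}sg|\le R+2r_0$ for $s\in S$. So the tuple $(g^{-1}sg)_{s\in S}$ has finitely many possible values, and it determines the coset $Ag$. Hence the set $\{\delta_S\le\delta_S(o)+1+C\}$ lies within some distance $D_0$ of $Ao$.

Let $ao$ be a point of $Ao$ closest to $x$. Put $\lambda=1/(\delta_S(x)+1)$ and $y=\sigma(ao,x,\lambda)$. Since $\delta_S(ao)=\delta_S(o)$, the point $y$ belongs to the above set. Therefore
$$d(x,ao)\le d(x,y)+D_0\le(1-\lambda)d(x,ao)+C+D_0.$$
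Take $C_1=C+D_0$. $\square$

Let $\mathcal H_\Lambda\subseteq\mathcal H$ be the closure of $\{h_{\gamma o}:\gamma\in\Lambda\}$. For $x\in X$, let $\Phi(x)$ be the continuous function $h\mapsto h(x)$ on $\mathcal H_\Lambda$. Writing $(\gamma\cdot\varphi)(h)=\varphi(\gamma^{-1}h)$, we have
$$\|\Phi(x)-\Phi(y)\|_\infty\le d(x,y),\qquad\Phi(\gamma x)=\Phi(\gamma o)+\gamma\cdot\Phi(x)\quad(\gamma\in\Lambda).\tag{3}$$
For $z\in Z$ and $\gamma\in\Lambda$ we have $d(\gamma o,zx)=d(\gamma z^{-1}o,x)$. Hence
$$\|\Phi(zx)-\Phi(x)\|_\infty\le|z|.\tag{4}$$
An *invariant measure* will mean a $\Lambda$-invariant Radon probability measure on $\mathcal H_\Lambda$.

**Lemma 8.** *There are an invariant measure $m_A$ and $c_1>0$ such that $\max_{h\in\operatorname{supp}m_A}h(ao)\ge c_1|a|$ for all but finitely many $a\in A$.*

*Proof.* Put $\tau(a)=\lim|a^n|/n$. Since $A$ is finitely generated, abelian and undistorted, there is $c_1>0$ with $\tau(a)\ge c_1|a|$ for all but finitely many $a$.

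Fix $a\in A$. The mean of $\Phi(ao)$ over the points $h_{a^{-k}o}$, $0\le k<n$, is $|a^n|/n$. A weak-$*$ cluster point of these averages is an $a$-invariant probability measure for which $\int\Phi(ao)=\tau(a)$.

The set of all such measures is compact and convex. It is also $\Lambda$-invariant. Indeed, $a$ is central in $\Lambda$, so (3) gives
$$\Phi(ao)+a\cdot\Phi(\gamma o)=\Phi(\gamma o)+\gamma\cdot\Phi(ao),$$
and hence $\int\gamma\cdot\Phi(ao)=\int\Phi(ao)$ for every $a$-invariant measure. By amenability, the set contains an invariant measure $m_a$. Let $m_A$ be a convex combination of the countably many $m_a$ with positive weights. $\square$

Call an invariant measure *adapted* if its support contains that of $m_A$.

**Lemma 9.** *Let $m$ be adapted, let $\Omega\subseteq\mathcal H_\Lambda$ be nonempty and $\Lambda$-invariant, and let $c>0$. There is no family of points $y_t$, defined for all large $t$, with*
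$$d(o,y_t)\le t+O(1),\qquad\sup_{h\in\Omega}h(y_t)\le-ct+O(1),\qquad\sup_{h\in\operatorname{supp}m}h(y_t)\le O(1).$$

*Proof.* Suppose there is, and fix $\varepsilon>0$. By (3) and (4), Lemma 6 applies to
$$f_t=\max\Big\{d(o,\cdot)-2t,\ \ \sup_{h\in\Omega}h+ct/2,\ \ \sup_{h\in\operatorname{supp}m}h-\varepsilon t\Big\}.$$
For large $t$ we obtain $x$ with $f_t(x)\le0$ and $\delta_S(x)\le\varepsilon t$. The second term of $f_t$ forces $d(o,x)\ge ct/2$. By Lemma 7 there is $a\in A$ with $d(x,ao)\le2C_1\varepsilon t$. Thus
$$|a|\ge(c/2-2C_1\varepsilon)t,\qquad h(ao)\le(1+2C_1)\varepsilon t\quad\text{for all }h\in\operatorname{supp}m.$$
For small $\varepsilon$ and large $t$, this contradicts Lemma 8. $\square$

We use Lemma 9 twice. The first application shows that $\Phi$ does not distort the orbit of $\Lambda$.

**Lemma 10.** *There are an adapted measure $m$ and $c_0>0$ such that $\|\Phi(\gamma o)\|_{L^1(m)}\ge c_0|\gamma|$ for all but finitely many $\gamma\in\Lambda$.*

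*Proof.* Suppose not. Then for every adapted $m$ the compact set
$$\Omega_m=\bigcap_{k\ge1}\overline{\big\{h_{\gamma o}:\ \gamma\in\Lambda,\ |\gamma|\ge k,\ \|\Phi(\gamma o)\|_{L^1(m)}\le|\gamma|/k\big\}}$$
is nonempty. It is $\Lambda$-invariant by (3). Moreover, $\Omega_{(m+m')/2}\subseteq\Omega_m\cap\Omega_{m'}$. So the intersection of all the $\Omega_m$ is nonempty, compact and invariant. By amenability it carries an invariant measure $m_0$. Put $\Omega=\operatorname{supp}m_0$ and $m=(m_0+m_A)/2$. Then $\Omega\subseteq\Omega_m\cap\operatorname{supp}m$.

Fix $h\in\Omega$ and $t>0$. There is a net $\gamma_\alpha$ with
$$h_{\gamma_\alpha o}\to h,\qquad|\gamma_\alpha|\to\infty,\qquad\|\Phi(\gamma_\alpha o)\|_{L^1(m)}/|\gamma_\alpha|\to0.$$
By convexity, the points $y_\alpha=\sigma(o,\gamma_\alpha o,t/|\gamma_\alpha|)$ satisfy
$$d(o,y_\alpha)\le t+C,\qquad h_{\gamma_\alpha o}(y_\alpha)\le-t+C,\qquad\Phi(y_\alpha)\le t\,\Phi(\gamma_\alpha o)/|\gamma_\alpha|+C.$$
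A subnet lies in a single ball of radius $r_0$. Its centre $y=y(h,t)$ satisfies
$$d(o,y)\le t+C+r_0,\qquad h(y)\le-t+C+r_0,\qquad\Phi(y)\le C+r_0.$$
The last inequality holds $m$-almost everywhere, and hence on $\operatorname{supp}m$ by continuity.

Given $h_1,\dots,h_\nu\in\Omega$, let $\bar y$ be the average of the points $y(h_i,t)$. Then $d(o,\bar y)\le t+O(1)$, and $\Phi(\bar y)\le O(1)$ on $\operatorname{supp}m$. Since $\Omega\subseteq\operatorname{supp}m$, we also have $h_i(\bar y)\le-t/\nu+O(1)$ for each $i$. These bounds do not depend on the $h_i$. So Lemma 5 applies to the family
$$\{d(o,\cdot)-t\}\ \cup\ \{h+t/\nu:h\in\Omega\}\ \cup\ \operatorname{supp}m.$$
It gives points $y_t$ contradicting Lemma 9. $\square$

Fix $m$ and $c_0$ as in Lemma 10, and put $F(x)=\int\Phi(x)\,dm$. Let $P$ be the orthogonal projection of $L^2(m)$ onto the $\Lambda$-invariant functions. It is a conditional expectation, so it preserves order and integrals. From now on, inequalities between functions hold almost everywhere.

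**Lemma 11.** *For every $c>0$ there is $\varepsilon>0$ such that, for all large $t$ and all $y\in X$,*
$$d(o,y)\le t\ \text{ and }\ P\Phi(y)\le\varepsilon t\quad\Longrightarrow\quad F(y)\ge-ct.$$

*Proof.* Put $C_2=C+r_0+1$. Let $\mathcal C$ be the set of $\psi\in L^2(m)$ such that for every $t>0$ there is $y$ with $d(o,y)\le t+C_2$ and $\Phi(y)\le t\psi+C_2$.

*Claim.* Suppose that $s_n\to\infty$, that $\psi_n\to\psi$ weakly, and that there are points $x_n$ with $d(o,x_n)\le s_n+O(1)$ and $\Phi(x_n)\le s_n\psi_n+O(1)$. Then $\psi\in\mathcal C$.

Indeed, for fixed $t$ the points $x_n'=\sigma(o,x_n,t/s_n)$ satisfy $d(o,x_n')\le t+C+o(1)$ and $\Phi(x_n')\le t\psi_n+C+o(1)$. Infinitely many of them lie in one ball of radius $r_0$. Weak limits preserve inequalities, so the centre of this ball is the required $y$.

Apply the Claim to the witnesses at $t=n$ for elements of $\mathcal C$, to their midpoints $\sigma(\cdot,\cdot,1/2)$, and to their translates by a fixed $\gamma\in\Lambda$. This shows that $\mathcal C$ is norm-closed, convex and $\Lambda$-invariant.

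Suppose the lemma fails for some $c$. Then there are $t_n\to\infty$ and points $x_n$ with
$$d(o,x_n)\le t_n,\qquad P\Phi(x_n)\le t_n/n,\qquad F(x_n)<-ct_n.$$
A subsequence of $\Phi(x_n)/t_n$ converges weakly to some $\varphi$, with $P\varphi\le0$ and $\int\varphi\,dm\le-c$. By the Claim, $\varphi\in\mathcal C$. The element of least norm in the closed convex hull of $\Lambda\cdot\varphi$ is invariant, so it equals $P\varphi$. Hence $P\varphi\in\mathcal C$.

The set $\{P\varphi\le-c\}$ has positive measure and is invariant up to null sets. Let $\Omega$ be the support of the restriction of $m$ to this set. By continuity, the points $y_t$ witnessing $P\varphi\in\mathcal C$ satisfy $\Phi(y_t)\le-ct+C_2$ on $\Omega$ and $\Phi(y_t)\le C_2$ on $\operatorname{supp}m$. This contradicts Lemma 9. $\square$

### 4.3 Proof of Theorem D

Put $c=c_0/64$, and take $\varepsilon\le\min(c,1)$ as in Lemma 11. Fix $r\ge2C/\varepsilon$ with $c_0r/16>2C+2+2r_0$.

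Let $t$ be large. Suppose that $\gamma_1,\dots,\gamma_M\in\Lambda$ satisfy $|\gamma_i|\le t/4$ and $d(\gamma_io,\gamma_jo)>t/8$ for $i\ne j$. We will bound $M$ independently of $t$.

By (3), the map $\chi(\gamma)=P\Phi(\gamma o)$ is a homomorphism $\Lambda\to L^\infty(m)$ with $\|\chi(\gamma)\|_\infty\le|\gamma|$. Its image spans a finite-dimensional space, because $\Lambda$ is finitely generated. The ball of radius $t/4$ in this space is covered by $O(1)$ sets of diameter at most $\varepsilon t/2$. Keep the $\gamma_i$ whose images lie in the most populated of these sets, and multiply them on the left by the inverse of one of them. After losing a bounded factor in $M$, we may thus assume
$$|\gamma_i|\le t/2,\qquad\|\chi(\gamma_i)\|_\infty\le\varepsilon t/2,\qquad d(\gamma_io,\gamma_jo)>t/8\quad(i\neq j).$$

Put $\lambda=r/t$ and
$$U=\{y:\ d(o,y)\le t,\ P\Phi(y)\le\varepsilon t\}.$$
This set contains $o$. Since $r/2\ge\varepsilon r/2\ge C$, convexity shows that each map $y\mapsto\sigma(y,\gamma_io,\lambda)$ sends $U$ into $U$. By Lemma 11, $F\ge-ct$ on $U$. Choose $u\in U$ with $F(u)\le\inf_UF+1$, and put $w_i=\sigma(u,\gamma_io,\lambda)$. Then $d(u,w_i)\le2r+C$.

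The functions
$$D_i=(1-\lambda)\Phi(u)+\lambda\Phi(\gamma_io)+C-\Phi(w_i)$$
are nonnegative by convexity. Since $F(w_i)\ge F(u)-1$, we have
$$\|D_i\|_1\le-\lambda F(u)+\lambda F(\gamma_io)+C+1\le2cr+C+1.$$
By (3) and Lemma 10, $\|\Phi(\gamma_io)-\Phi(\gamma_jo)\|_1\ge c_0t/8$ for $i\ne j$. Consequently
$$d(w_i,w_j)\ge\|\Phi(w_i)-\Phi(w_j)\|_1\ge c_0r/8-4cr-2C-2>2r_0.$$
So there are at most $\beta(2r+C)$ points $w_i$, and $M$ is bounded as claimed.

Let $V(R)=\#\{\gamma\in\Lambda:|\gamma|\le R\}$. Applying the bound to a maximal separated family gives a constant $M_0$ with $V(t/4)\le M_0V(t/8)$ for all large $t$. Thus $V$ grows at most polynomially. Since $|\gamma|$ is at most a constant times the word length of $\gamma$ in $\Lambda$, the group $\Lambda$ has polynomial growth.

By Gromov's theorem [G], $\Lambda$ is virtually nilpotent. As $G$ is semihyperbolic, $\Lambda$ is virtually abelian, and hence so is $\Gamma$. $\square$

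## 5. Proof of Theorem A

### 5.1 The hypotheses of Theorems C and D

*Injective spaces.* Property (H) holds with $\nu=2$. Lang [La, Prop. 3.8] constructs an isometry-equivariant geodesic bicombing satisfying (C) with $C=0$. This bicombing also makes $G$ semihyperbolic [AlB]. Property (M) is Lemma 1.

*Systolic complexes.* Let $X$ be the vertex set, with the metric of the 1-skeleton. This graph is bridged, so it is weakly modular and its balls are geodesically convex [Ch, CCHO]. Thus (M) holds by Lemma 1.

In a weakly modular graph, the Helly number of the geodesically convex sets equals the clique number [BC]. The clique number is finite here, so (H) holds. Systolic groups are biautomatic [JŚ], and hence semihyperbolic.

For (C), we use the *Euclidean geodesics* of Osajda and Przytycki [OP1]. They assign to vertices $x,y$ at distance $n$ a sequence of simplices $\delta_0=x,\delta_1,\dots,\delta_n=y$, through which there passes a 1-skeleton geodesic $(r_k)$ with $r_k\in\delta_k$. The assignment is equivariant, and exchanging $x$ and $y$ reverses the sequence. By [OP1, Thm C], there is a universal constant $C'$ such that any such geodesics $(r_k)_{k\le n}$ from $x$ to $y$ and $(r'_k)_{k\le n'}$ from $x$ to $y'$ satisfy
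$$d\big(r_{\lfloor\lambda n\rfloor},r'_{\lfloor\lambda n'\rfloor}\big)\le\lambda\,d(y,y')+C'\qquad(0\le\lambda\le1).$$
Let $\sigma(x,y,\lambda)$ be any vertex of $\delta_{\lfloor\lambda n\rfloor}$. Different choices are within distance 1, so $\sigma$ is equivariant up to distance 1. Applying the inequality once at each end gives (C).

In both cases, Theorem C shows that every non-amenable subgroup of $G$ contains a free group of rank two that is undistorted in $G$. Theorem D shows that every finitely generated amenable subgroup is virtually abelian. It remains to show that amenable subgroups are finitely generated.

### 5.2 Finite generation

**Lemma 12.** *The orders of finite subgroups of $G$ and the ranks of its free abelian subgroups are bounded. Every abelian subgroup of $G$ is finitely generated.*

*Proof.* A systolic group has finitely many conjugacy classes of finite subgroups [Prz]. Its solvable subgroups are finitely generated and virtually abelian of rank at most two [Pry].

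Now let $X$ be injective. Since the action is geometric,
$$n(R)=\sup_{x\in X}\#\{g\in G:d(x,gx)\le R\}$$
is finite. Finite subgroups fix a point [La, Prop. 1.2], so they have order at most $n(0)$.

By [La, Props. 3.1 and 3.7], there is an equivariant map
$$p\colon\{f\colon X\to\mathbb R\ :\ f(x)+f(y)\ge d(x,y)\text{ for all }x,y\}\longrightarrow X$$
that is 1-Lipschitz for the supremum distance.

Let $B\cong\mathbb Z^k$ be a subgroup of $G$, written additively. It is undistorted, so the stable length $\tau$ extends to a norm on $V=B\otimes\mathbb R$. Fix $\lambda\in(1,2]$. Approximating all directions in $V$ by finitely many rational ones shows that $|b|-\lambda\tau(b)$ is bounded above on $B$. Choose $D$ so that $B$ is $D$-dense in $V$. Then
$$f_v(x)=\sup_{b\in B}\big(d(x,bo)-\lambda\tau(b-v)\big)+\lambda D$$
is finite. It dominates $d(\cdot,bo)$ for some $b$, so it lies in the domain of $p$. The map $\psi\colon V\to X$, $\psi(v)=p(f_v)$, is $B$-equivariant and $\lambda$-Lipschitz.

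Every $b\in B$ with $\tau(b)\le1$ moves $\psi(0)$ by at most 2. Applying this to cyclic $B$, we find that every element of $G$ of infinite order has $\tau\ge1/n(2)$.

Next we bound $k$. By Riesz's lemma there are $u_1,\dots,u_k\in B\otimes\mathbb Q$ with $\tau(u_i)\le5r_0$ and $\tau(u_i-u_j)\ge3r_0$ for $i\ne j$.

For $u\in B\otimes\mathbb Q$, the function $v\mapsto d(\psi(v),\psi(v+u))$ on the torus $V/B$ is at most $\lambda\tau(u)$. Its mean is at least $\tau(u)$. Indeed, if $q\geq1$ is an integer with $qu\in B$, then
$$\sum_{j=0}^{q-1}d\big(\psi(v+ju),\psi(v+(j+1)u)\big)\ge d\big(\psi(v),\psi(v+qu)\big)\ge q\,\tau(u).$$
Hence the following sum of nonnegative terms has mean at most $10r_0k^2(\lambda-1)$:
$$\sum_{i<j}\Big(\lambda\tau(u_i-u_j)-d\big(\psi(v+u_i),\psi(v+u_j)\big)\Big).$$
For $\lambda$ close to 1, it is less than $r_0$ at some $v$. The points $\psi(v+u_i)$ are then pairwise more than $2r_0$ apart and lie in $B(\psi(v),10r_0)$. So $k\le\beta(10r_0)$.

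Finally, let $H\le G$ be abelian. By the above, it has finite torsion subgroup and finite rank. The function $\tau$ extends to a seminorm on the finite-dimensional space $H\otimes\mathbb R$, and is at least $1/n(2)$ on the nonzero elements of the image of $H$. That image is therefore discrete, so $H$ is finitely generated. $\square$

Let $H\le G$ be amenable, and let $H'\le H$ be finitely generated. Then $H'$ is virtually abelian. We claim that it has an abelian subgroup whose index is bounded in terms of $G$ alone.

The group $H'$ has a finite normal subgroup $F$ with crystallographic quotient. By Lemma 12, the order of $F$ and the rank of the quotient are bounded. So the elements that centralise $F$ and map to translations form a subgroup of bounded index. This subgroup is a central extension of a lattice by a subgroup of $F$. Its $|F|$-th powers therefore commute, and they generate an abelian subgroup of bounded index. This proves the claim.

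Thus, for some fixed $n$, every finitely generated subgroup of $H$ has a homomorphism to the symmetric group $S_n$ with abelian kernel. By compactness of $S_n^{\,H}$, so does $H$; this is Sabok's argument in [LP, Lemma 12.2]. The kernel is finitely generated by Lemma 12. Hence $H$ is finitely generated and virtually abelian, which completes the proof of Theorem A. $\square$
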